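\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[A closed formula for Fefferman's expansion]{A closed formula for the
Bergman kernel expansion\\ of strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

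\begin{abstract}
We prove a closed formula for all coefficients in Fefferman's expansion of the
Bergman kernel, including the logarithmic term. The coefficients are sums over
directed graphs, evaluated on the ambient Lorentz--K\"ahler metric of an
arbitrary defining function. The formula holds for every smooth strictly
pseudoconvex domain, for weighted Bergman and Szeg\H o kernels, and with values
in any Hermitian holomorphic vector bundle. For disc bundles it gives the
Tian--Yau--Zelditch expansion with an arbitrary twisting bundle, and H.~Xu's
formula when that bundle is trivial.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a relatively compact domain with smooth strictly pseudoconvex
boundary in a complex manifold $X$ of dimension $n\ge2$. Let $\rho$ be a smooth
defining function, positive in $\Omega$. Fix a smooth volume form $dv$ and a
Hermitian holomorphic vector bundle $(\mathcal E,h)$ on $X$. Put
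$Y_\gamma(s)=s_+^\gamma/\Gamma(\gamma+1)$ for $\gamma>-1$, and let $Y_{-1}$ be
the Dirac mass at $0$. For $\alpha\ge-1$ consider the norm
\begin{equation}
\|f\|_\alpha^2=\int |f|_h^2\,Y_\alpha(\rho)\,dv .
\end{equation}
For $\alpha>-1$, let $\mathcal H_\alpha$ be the space of holomorphic sections
over $\Omega$ of finite norm. Let $\mathcal H_{-1}$ be the Hardy space, the
completion of the holomorphic sections that are smooth on $\overline\Omega$. If
$\{f_j\}$ is an orthonormal basis, the reproducing kernel is given in local
frames by
\begin{equation}
K_\alpha(x,y)=\sum_j f_j(x)f_j(y)^* .
\end{equation}
Thus $K_0$ is the {\it Bergman kernel} and $K_{-1}$ is a {\it Szeg\H o kernel}.
The shape of the singularity was found in \cite{Fef1,BS}. See \cite{Eng2} for
weights and \cite{Cat} for vector bundles.

\begin{theorem}[Fefferman]\label{fef}
Let $X=\C^n$, let $dv$ be Lebesgue measure and let $\mathcal E=\C$ with the
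trivial metric. There are $\varphi,\psi\in C^\infty(\overline\Omega)$ such that
$\pi^nK_0(x,x)=\varphi\rho^{-n-1}+\psi\log\rho$.
\end{theorem}

Fefferman \cite{Fef2,Fef3} proposed to express $\varphi$ and $\psi$ by Weyl
invariants of an ambient metric. That such an expression exists was proved by
Fefferman and Bailey--Eastwood--Graham \cite{BEG} for $\varphi$, and by Hirachi
\cite{Hir1} for $\psi$. Hirachi \cite{Hir2} also studied the family $K_\alpha$
in this way. The invariant theory does not supply the constants in the
expression. These have been found in low weight by Graham \cite{Gra} and
Hirachi--Komatsu--Nakazawa \cite{HKN1,HKN2}. The work of Kashiwara \cite{Kas} and
Boutet de Monvel \cite{Bou} gives an algorithm in coordinates.

More is known in the presence of a circle symmetry. Let $(L,e^{-\phi})$ be a
positive line bundle on a compact manifold $M$ of dimension $n$. Put
$g_{i\bar j}=\phi_{i\bar j}$ and
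$\omega=\frac{\sqrt{-1}}{2\pi}\pa\dbar\phi$. By Zelditch \cite{Zel} and Catlin
\cite{Cat}, the Bergman kernel of $H^0(M,\mathcal E\otimes L^m)$ for the volume
form $\omega^n/n!$, viewed on the diagonal as an endomorphism of $\mathcal E$,
satisfies
\begin{equation}\label{tyz}
B_m\sim a_0m^n+a_1m^{n-1}+a_2m^{n-2}+\cdots .
\end{equation}
The first coefficients were computed in \cite{Lu,Eng1}; see \cite{MM} for
nontrivial $\mathcal E$. For $\mathcal E=\C$, H.~Xu \cite{Xu1} wrote every $a_k$
as a sum over directed graphs, with coefficients given by a determinant. He
expressed the hope that this would be useful in Fefferman's program. Graph
formulas for the boundary expansion were then obtained on complete Reinhardt
domains by Xu \cite{Xu2} and Engli\v s--Xu \cite{EX}. Following Lu--Tian
\cite{LT}, the full boundary expansion has recently been related to \eqref{tyz}
by Ebenfelt--Xiao--Xu \cite{EXX1,EXX2} for disc and circle bundles, and by
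Palmieri--Shen \cite{PS} for Sasakian manifolds. We know of no closed formula in
all orders without a symmetry assumption.

In this paper we remove both the symmetry and the restriction $\mathcal E=\C$
from Xu's theorem. The statement needs some terminology on graphs.

A {\it marked digraph} $G$ is a finite directed graph, with loops and multiple
edges allowed, whose vertices are a set $V$ of {\it ordinary} vertices and a
list $v_1,\dots,v_p$ of {\it marked} vertices, $p\ge0$. Automorphisms act on
vertices and edges and fix each $v_i$. The {\it weight} of $G$ is the number of
edges minus $|V|$. We call $G$ {\it stable} if the indegree and outdegree are at
least $2$ at ordinary vertices and at least $1$ at marked vertices. Let
$\mathcal G(k)$ be the finite set of isomorphism classes of stable marked
digraphs of weight $k$. The empty graph has weight $0$. We call $G$
{\it admissible} if
\begin{enumerate}
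\item[(a)] there is no directed path from $v_i$ to $v_j$ with $i<j$;
\item[(b)] after all marked vertices are identified, every connected component
is strongly connected.
\end{enumerate}
Let $c(G)$ be the number of connected components of $G$ without marked vertices.
For $\kappa\in\mathbb R$ put $z_\kappa(G)=0$ if $G$ is not admissible, and
otherwise
\begin{equation}\label{z}
z_\kappa(G)=\frac{(-1)^{|V|+p+c(G)}}{|\Aut(G)|}
\sum_{\mathcal C}(-\kappa)^{|\mathcal C|}.
\end{equation}
Here $\mathcal C$ runs over all sets of vertex-disjoint directed cycles through
ordinary vertices only. The empty set contributes $1$. Let $A$ be the adjacency
matrix of the ordinary vertices. Expanding $\det(I-A)$ over permutations gives,
for admissible $G$,
\begin{equation}\label{z01}
z_0(G)=\frac{(-1)^{|V|+p+c(G)}}{|\Aut(G)|},\qquad
z_1(G)=(-1)^{p+c(G)}\frac{\det(A-I)}{|\Aut(G)|}.
\end{equation}

Let $g_{i\bar j}=\Phi_{i\bar j}$ be a K\"ahler metric, possibly indefinite, and
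let $|f|^2=f^*Hf$ be a Hermitian metric written in a holomorphic frame. The
{\it value} $G(g,H)$ is defined as follows. At each vertex take one $\pa$ for
every outgoing edge and one $\dbar$ for every incoming edge. Place
$\pa^\ba\dbar^\bb\Phi$ at an ordinary vertex and $H^{-1}\pa^\ba\dbar^\bb H$ at a
marked vertex. Contract the two indices of each edge with $g^{i\bar j}$, and
multiply the matrices in the order $v_1,\dots,v_p$. Using normal coordinates and
a normal frame at the point of evaluation, set
\begin{equation}\label{ak}
a_k^\kappa(g,H)=\sum_{G\in\mathcal G(k)}z_\kappa(G)\,G(g,H).
\end{equation}
This is a Weyl invariant, that is, a universal sum of contractions of the two
curvature tensors and their covariant derivatives (Remark \ref{normal}).

Now take a chart $U$ at a boundary point of $\Omega$, with Lebesgue measure
$dV$, and a frame of $\mathcal E$. On $U$ we have
\[
J=(-1)^n\det\begin{pmatrix}\rho&\rho_i\\ \rho_{\bar j}&\rho_{i\bar j}
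\end{pmatrix}>0
\]
if $U$ is small. The {\it ambient metric} of $\rho$ is the Lorentz--K\"ahler
metric $\tilde g$ on $\C^*\times U$ with potential $-|z_0|^2\rho(z)$. It has
$\det\tilde g=-|z_0|^{2n}J$. Its invariants are regarded as functions on $U$ by
setting $z_0=1$. We write
\begin{equation}\label{W}
|f|_h^2\,dv=f^*Wf\,dV,\qquad W=J^\kappa H ,
\end{equation}
where $\kappa$ may be chosen at will and then determines $H$. For a Hermitian
matrix function $u$, let $\hat u(x,y)=\hat u(y,x)^*$ be an almost analytic
extension: $\hat u(x,x)=u(x)$, and $\dbar_x\hat u$, $\pa_y\hat u$ vanish to
infinite order on $x=y$. Finally, put
\[
\Psi_\beta(s)=\Gamma(\beta)s^{-\beta}\quad(\beta\ne0,-1,\dots),\qquad
\Psi_{-l}(s)=-\frac{(-s)^l}{l!}\log s\quad(l=0,1,\dots).
\]

Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$, $\rho$, $dv$ and $(\mathcal E,h)$ be as above, and let
$\alpha\ge-1$.
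\begin{enumerate}
\item[i)] $K_\alpha$ is smooth on $\overline\Omega\times\overline\Omega$ away
from the diagonal of $\pa\Omega$.
\item[ii)] Near each point of that diagonal,
\begin{equation}\label{exp}
K_\alpha(x,y)\sim\frac1{\pi^n}\sum_{k\ge0}\hat b_k(x,y)\,
\Psi_{n+1+\alpha-k}\bigl(\hat\rho(x,y)\bigr).
\end{equation}
That is, for every $\mu$, the difference between $K_\alpha$ and any sufficiently
long partial sum is of class $C^\mu$ up to the boundary.
\item[iii)] The coefficients do not depend on $\alpha$, and
\begin{equation}\label{bk}
b_k=J^{1-\kappa}\sum_{G\in\mathcal G(k)}z_\kappa(G)\,G(\tilde g,H)\,H^{-1}.
\end{equation}
\end{enumerate}
\end{theorem}

The new content is iii), but the proof gives i) and ii) as well. The
circle-invariant case is the following theorem. For $\mathcal E=\C$ with the
trivial metric only graphs with $p=0$ contribute, and it is Theorem 1.2 of
\cite{Xu1}.

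\begin{theorem}\label{bundle}
For every Hermitian holomorphic vector bundle $(\mathcal E,H)$ on $M$, the
coefficients in \eqref{tyz} are
\[
a_k=\sum_{\substack{G\in\mathcal G(k)\\ G\ \mathrm{admissible}}}
(-1)^{p+c(G)}\frac{\det(A-I)}{|\Aut(G)|}\,G(g,H).
\]
\end{theorem}

For the classical Bergman kernel we obtain all the constants in Fefferman's
program. Write $a_k^\kappa=a_k^\kappa(\tilde g,1)$. This is a sum over unmarked
stable graphs whose components are strongly connected.

\begin{corollary}\label{cor}
Let $\varphi,\psi$ be as in Theorem \ref{fef}.
\begin{enumerate}
\item[i)] For every defining function $\rho$,
\[
\varphi=J\sum_{k=0}^n(n-k)!\,a_k^0\,\rho^k+O(\rho^{n+1}),\qquad
\psi\sim-J\sum_{l\ge0}\frac{(-\rho)^l}{l!}\,a^0_{n+1+l}.
\]
\item[ii)] If $\rho$ is a Fefferman defining function, that is,
$J=1+O(\rho^{n+1})$, then
\[
\varphi=\sum_{k=0}^n(n-k)!\,a_k^1\,\rho^k+O(\rho^{n+1}).
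\]
\end{enumerate}
\end{corollary}

So Fefferman's coefficients in $\varphi$ are, up to factorials, the
Tian--Yau--Zelditch coefficients of the ambient metric. In case ii) the factor
$J$ in $\psi$ is also given explicitly by Weyl invariants (Proposition
\ref{J}).

The key point of the proof is that integration by parts on the ambient space is
realized exactly by the kernels $\Psi_\beta(\hat\rho)Y_\gamma(\rho)$ on
$\Omega$, and that changing $\alpha$ only multiplies the test function by a
power of $z_0$. Several ideas are borrowed. Inverting an operator on a formal
Fock space is Karabegov's approach \cite{Kar1} to Gammelgaard's star product
formula \cite{Gam}; see \cite{Kar2} for star products on endomorphism bundles.
The division argument in Section \ref{local} adapts that of
Berman--Berndtsson--Sj\"ostrand \cite{BBS}. Comparing the true kernel with a
Cauchy--Fantappi\`e kernel goes back to Kerzman--Stein \cite{KS}, and we use the
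weighted kernels of \cite{BA,And}. The main external input is Kohn's regularity
theorem, stated in Section \ref{proof}.

\section{Formal Laplace integrals}

Let $\zeta,\eta$ be two $d$-tuples of formal variables. Give the monomial
$\hbar^k\zeta^\ba\eta^\bb$, $k\in\mathbb Z$, the degree $2k+|\ba|+|\bb|$. Let
$\mathcal A$ be the algebra of series with finitely many terms below each degree.
Coefficients may be vectors or matrices. Let $D=g_{i\bar j}\zeta^i\eta^j+D'$,
where $g$ is an invertible matrix and $D'\in\C[[\zeta,\eta]]$ has order at least
$3$. For $u\in\mathcal A$ put
\[
\Pi u=\exp(\hbar g^{i\bar j}\pa_{\zeta^i}\pa_{\eta^j})u\big|_{\zeta=0},\qquad
\langle u\rangle=\Pi u\big|_{\eta=0},\qquad
\cI_D(u)=\frac{\langle ue^{-D'/\hbar}\rangle}{\det g}.
\]
For $\eta=\bar\zeta$ and $g>0$, $\cI_D(u)$ is the Laplace expansion of
$(\pi\hbar)^{-d}\int ue^{-D/\hbar}dV$; compare \cite{Eng1}. We use only the
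formal definition, so no positivity is needed.

\begin{lemma}\label{parts}
The functional $\cI_D$ has the following properties.
\begin{enumerate}
\item[i)] $\cI_D(\pa_\xi u-\hbar^{-1}u\,\pa_\xi D)=0$ if $\xi$ is any of the
variables $\zeta^i,\eta^j$.
\item[ii)] If $F$ is an invertible formal change of the variables
$(\zeta,\eta)$ fixing $0$, whose linear part does not mix $\zeta$ and $\eta$,
then $\cI_{D\circ F}((u\circ F)\det F')=\cI_D(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\langle g_{i\bar j}\zeta^iu\rangle=\hbar\langle\pa_{\eta^j}u\rangle$,
and similarly with $\zeta$ and $\eta$ exchanged. Applied to
$ue^{-D'/\hbar}$, this gives i).

For linear $F$, ii) is clear from the definition. So assume $F'(0)=I$. Put
$F_s=\mathrm{id}+s(F-\mathrm{id})$, $D_s=D\circ F_s$,
$u_s=(u\circ F_s)\det F_s'$ and $Z_s=(F_s')^{-1}\dot F_s$. Then
$\dot D_s=Z_sD_s$ and $\dot u_s=\operatorname{div}(u_sZ_s)$. The quadratic part
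of $D_s$ is constant, so by i)
\[
\frac d{ds}\cI_{D_s}(u_s)
=\cI_{D_s}\bigl(\operatorname{div}(u_sZ_s)-\hbar^{-1}u_sZ_sD_s\bigr)=0 .\qedhere
\]
\end{proof}

Let $\Phi$ be a smooth real function near $x\in\C^d$ with
$g=(\Phi_{i\bar j})$ invertible, and let $W$ be a smooth positive Hermitian
matrix function. We identify functions of $y$ with their Taylor series in
$\zeta=y-x$ and $\eta=\bar y-\bar x$. Let $D$ be Calabi's diastasis, obtained
from $\Phi$ by deleting the terms independent of $\zeta$ and those independent
of $\eta$.

\begin{definition}
A {\it reproducing symbol} for $(\Phi,W)$ at $x$ is a matrix
$\mathsf b\in\mathcal A$, independent of $\zeta$, such that
$\cI_D(\mathsf bWf)=f(0)$ for every vector $f$ of power series in $\zeta$.
\end{definition}

\begin{lemma}\label{neumann}
Write $We^{-D'/\hbar}=W(x)(1+Q)$ and $Tu=\Pi(uQ)$. There is a unique reproducing
symbol, namely
\[
\mathsf b=\det g(x)\sum_{l\ge0}(-1)^l\,(T^l1)\,W(x)^{-1}.
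\]
\end{lemma}
\begin{proof}
The Leibniz rule gives $\langle uf\rangle=\langle(\Pi u)f\rangle$ for
$f=f(\zeta)$. A series independent of $\zeta$ is determined by its pairings with
all $\zeta^\ba$, and $\langle f\rangle=f(0)$. Thus the reproducing property says
that $u=\mathsf bW(x)/\det g(x)$ satisfies $u+Tu=1$. All terms of $Q$ have
positive degree and $\Pi$ preserves degree, so $1+T$ is inverted by the Neumann
series.
\end{proof}

Now let $W=|\det g|^\kappa H$, and define a series $\mathsf a$ in $\hbar$ by
\begin{equation}\label{defa}
\mathsf b|_{\eta=0}=\det g\,|\det g|^{-\kappa}\,\mathsf a\,H^{-1}
\qquad\text{at }x .
\end{equation}

\begin{lemma}\label{invariant}
The series $\mathsf a$ is unchanged by holomorphic changes of coordinates. Under
a holomorphic change of frame $H\mapsto P^*HP$ it becomes
$P(x)^{-1}\mathsf aP(x)$.
\end{lemma}
\begin{proof}
If $\mathsf b$ is reproducing for $W$, then $P(x)^{-1}\mathsf b\,(P^*)^{-1}$ is
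reproducing for $P^*WP$. This gives the second claim. Consider a change of
coordinates with Jacobian $j$. By Lemma \ref{parts}, the pullback of $\mathsf b$
is reproducing for the weight $|j|^2W$, whereas the new weight is
$|j|^{2\kappa}W$. Taking $P=j^{\kappa-1}$, we see that $\mathsf b|_{\eta=0}$ is
multiplied by $|j(x)|^{2-2\kappa}$. So is $\det g\,|\det g|^{-\kappa}$.
\end{proof}

\section{Weyl invariants and graphs}

We now sum the series of Lemma \ref{neumann}. A {\it layering} of a digraph is a
surjection $\lambda$ from its vertices onto $\{1,\dots,l\}$, $l\ge0$, such that
$\lambda(\text{tail})\ge\lambda(\text{head})$ for every edge. Its sign is
$(-1)^l$. Let $\epsilon(G)$ be the sum of the signs of all layerings. The next
lemma is the classical computation of the M\"obius function of a distributive
lattice \cite[\S3.9]{Sta}.

\begin{lemma}\label{mobius}
If $G$ is a disjoint union of $c$ strongly connected digraphs, then
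$\epsilon(G)=(-1)^c$. Otherwise $\epsilon(G)=0$.
\end{lemma}
\begin{proof}
The empty graph has $\epsilon=1$. For nonempty $G$, removing the top layer gives
$\epsilon(G)=-\sum\epsilon(G|_Z)$, where $Z$ runs over the proper subsets of
vertices that no edge leaves. Call a strongly connected component a sink if no
edge leaves it. By induction, $Z$ contributes only if it is a union of $i$
sinks, and then $\epsilon(G|_Z)=(-1)^i$. There is at least one sink, so the sum
of $(-1)^i$ over all sets of sinks is zero. If $G$ is not the union of its
sinks, all these sets are proper and $\epsilon(G)=0$. Otherwise only the full
set is omitted, and $\epsilon(G)=(-1)^c$.
\end{proof}

\begin{lemma}\label{marked}
For a marked digraph $G$, the sum of the signs of the layerings with
$\lambda(v_1)<\dots<\lambda(v_p)$ is $(-1)^{p+c(G)}$ if $G$ is admissible, and
zero otherwise.
\end{lemma}
\begin{proof}
The case $p=0$ is Lemma \ref{mobius}. If condition (a) fails there are no such
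layerings. So assume $p\ge1$ and (a). For $Z\subset\{1,\dots,p-1\}$, form $G_Z$
by adding the edges $v_{i+1}\to v_i$ for all $i$, and the edges
$v_i\to v_{i+1}$ for $i\in Z$. The indicator of
$\lambda(v_i)<\lambda(v_{i+1})$ is the indicator of $\le$ minus the indicator of
$=$. Hence our sum equals $\sum_Z(-1)^{|Z|}\epsilon(G_Z)$.

Suppose $i\notin Z$. Cut a path from $v_i$ to $v_{i+1}$ in $G_Z$ at its marked
vertices. Some piece leads from $v_j$ to $v_{j'}$ with $j\le i<j'$. It is
neither an added edge nor, by (a), a path in $G$. So no such path exists. Since
$G_Z$ contains the edge $v_{i+1}\to v_i$, Lemma \ref{mobius} gives
$\epsilon(G_Z)=0$.

Only $Z=\{1,\dots,p-1\}$ remains. Its layerings are those of the graph in which
all marked vertices are identified, and this graph has $c(G)+1$ components. By
Lemma \ref{mobius}, the sum is $(-1)^{p-1}(-1)^{c(G)+1}$ if (b) holds, and zero
otherwise.
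\end{proof}

Call a marked digraph {\it semistable} if no marked vertex has degree zero, and
every ordinary vertex has indegree and outdegree at least $1$ and total degree at
least $3$. Twice the weight is
$\sum_{v\in V}(\deg v-2)+\sum_i\deg v_i$, so there are finitely many of each
weight.

\begin{proposition}\label{graph}
In any holomorphic coordinates and frame, the coefficient of $\hbar^k$ in
$\mathsf a$ is $\sum z_\kappa(G)G(g,H)$, summed over the semistable marked
digraphs of weight $k$. Consequently
$\mathsf a=\sum_{k\ge0}\hbar^ka_k^\kappa(g,H)$. The matrices
$a_k^\kappa(g,H)H^{-1}$ are Hermitian.
\end{proposition}
\begin{proof}
By Lemma \ref{neumann}, $\mathsf a=\sum_l(-1)^lT^l1|_{\eta=0}$. With
$\mathsf M=g(x)^{-1}\pa_\zeta\pa_\eta D'$ we have
\[
1+Q=\exp\Bigl(-\frac{D'}\hbar
-\kappa\sum_{m\ge1}\frac{(-1)^m}m\operatorname{tr}\mathsf M^m\Bigr)
\,H(x)^{-1}H .
\]
Thus $Q$ is a sum over nonempty collections of the following pieces, divided by
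their symmetry factors:
\begin{itemize}
\item ordinary vertices, each with the factor $-\hbar^{-1}$;
\item directed cycles of ordinary vertices, with the factor $-\kappa(-1)^m$ for
a cycle of length $m$;
\item at most one marked vertex, coming from $H(x)^{-1}H-1$.
\end{itemize}
Each $\zeta$ is an outgoing half-edge and each $\eta$ an incoming one. In
$T^l1=\Pi(\cdots\Pi(\Pi(Q)Q)\cdots Q)$, every $\zeta$ of the $i$th factor is
contracted, with a factor $\hbar g^{-1}$, against an $\eta$ of one of the first
$i$ factors.

By Wick's rule, $T^l1|_{\eta=0}$ is therefore a sum over isomorphism classes of
triples $(G,\mathcal C,\lambda)$. Here $G$ is semistable, $\mathcal C$ is the set
of cycles coming from the traces, and $\lambda$ is the layering that records the
factor containing each vertex. It satisfies
$\lambda(v_1)<\dots<\lambda(v_p)$. A layering is constant on every directed
cycle, so there is no further condition linking $\mathcal C$ and $\lambda$. A
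cycle has as many edges as vertices. Hence, if $G$ has weight $k$, the triple
contributes
\[
\frac{(-1)^{|V|}(-\kappa)^{|\mathcal C|}\hbar^{k}}
{|\Aut(G,\mathcal C,\lambda)|}\,G(g,H).
\]
By the orbit-stabilizer formula we may instead sum over classes $G$ and over all
pairs $(\mathcal C,\lambda)$ on $G$, dividing by $|\Aut(G)|$. Summing over
$\lambda$ with Lemma \ref{marked} gives \eqref{z}.

In normal coordinates and a normal frame, the derivatives
$\pa^\ba\dbar_j\Phi$ with $|\ba|\ge2$, the derivatives $\pa^\ba H$ with
$|\ba|\ge1$, and their conjugates vanish at $x$ up to any prescribed order. Then
only stable graphs survive, and Lemma \ref{invariant} gives the second
assertion. Finally, reversing all edges and the order of the marked vertices
preserves $z_\kappa(G)$ and replaces $G(g,H)H^{-1}$ by its adjoint.
\end{proof}

\begin{remark}\label{normal}
Normal coordinates and frames exist in any signature. One truncates the series
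$g^{i\bar j}\pa_{\eta^j}D|_{\eta=0}$ and $H(\zeta,0)^{-1}$. At their center, the
derivatives of $\Phi$ and $H$ are universal polynomials in the curvatures and
their covariant derivatives. As in \cite{Xu1}, our formulas are closed in terms
of these normal tensors. For the conversion to covariant derivatives, see
\cite[\S2]{Xu1} and \cite{XY}.
\end{remark}

\section{The local Bergman kernel and the ambient metric}\label{local}

Fix a chart $U$ on which $J>0$, and $W$ as in \eqref{W}. A function on
$U\times U$ is {\it flat} if it vanishes to infinite order on $x=y$. Let $\cT$ be
the ring of smooth functions $u(x,y)$ with $\dbar_xu$ flat, modulo flat
functions. Taylor expansion in $x$ and Borel's lemma identify $\cT$ with
$C^\infty(U)[[x-y]]$. The almost analytic extension of $u\in C^\infty(U)$ is
$\hat u=\sum\pa^\ba u(y)(x-y)^\ba/\ba!$.

In this section $\rho$ and $W$ are evaluated at $y$, and a subscript $\bar j$
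means $\pa/\pa\bar y_j$. Put $r=\hat\rho$ and choose $\theta_i\in\cT$ with
\begin{equation}\label{theta}
r=\rho+\sum_{i=1}^n\theta_i\,(x_i-y_i),\qquad\text{and set}\quad
\cJ=(-1)^n\det\begin{pmatrix}\rho&\theta_i\\ \rho_{\bar j}&\theta_{i\bar j}
\end{pmatrix}.
\end{equation}
On $x=y$ we have $\theta_i=\rho_i$ and $\cJ=J$. An {\it amplitude} is an element
of $\cT[t,t^{-1},\sigma]$, or a matrix of such elements. On amplitudes divisible
by $\sigma$ define
\begin{equation}
\nabla_0=\frac\pa{\pa t}+\sigma^{-1}\rho-r,\qquad
\nabla_j=\frac\pa{\pa\bar y_j}+t(\sigma^{-1}\rho_{\bar j}-r_{\bar j}),
\quad1\le j\le n .
\end{equation}

\begin{lemma}\label{division}
Fix an integer $q\ge0$. There are smooth matrix functions $b_0,b_1,\dots$ on $U$
such that, for every $N\ge1$,
\begin{equation}\label{div}
t^n\sigma^q\cJ=\sum_{k<N}t^{n-k}\,\hat b_kW
+\sum_{j=0}^n\nabla_j(\sigma A_j)+t^{n-N}\sigma R ,
\end{equation}
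where the $A_j$ are amplitudes and $R$ has entries in $\cT[\sigma]$.
\end{lemma}
\begin{proof}
By \eqref{theta},
\begin{align*}
\ell_0&:=\rho-\sigma r=(1-\sigma)r+\textstyle\sum_i\theta_i(y_i-x_i),\\
\ell_j&:=\rho_{\bar j}-\sigma r_{\bar j}
=(1-\sigma)r_{\bar j}+\textstyle\sum_i\theta_{i\bar j}(y_i-x_i).
\end{align*}
The matrix of this linear system has determinant $\pm J$ on $x=y$, so it is
invertible over $\cT$. Hence $\ell_0,\dots,\ell_n$ generate the same ideal of
$\cT[\sigma]$ as $1-\sigma$ and the $y_i-x_i$.

Let $u$ be a matrix over $\cT[\sigma]$, and put $b=u|_{x=y,\sigma=1}W^{-1}$. Then
$u-\hat bW$ vanishes at $x=y$, $\sigma=1$. So it equals
$\sum_{j=0}^n\ell_ju_j$ for some matrices $u_j$ over $\cT[\sigma]$. Therefore
\[
t^mu=t^m\hat bW+\nabla_0(t^m\sigma u_0)
+\sum_{j=1}^n\nabla_j(t^{m-1}\sigma u_j)
-t^{m-1}\sigma\Bigl(mu_0+\sum_{j=1}^n\frac{\pa u_j}{\pa\bar y_j}\Bigr).
\]
Start with $m=n$ and $u=\sigma^q\cJ I$, and repeat with the last term.
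\end{proof}

\begin{proposition}\label{identify}
The functions $b_k$ of Lemma \ref{division} are given by \eqref{bk}. In
particular they are Hermitian and do not depend on $q$.
\end{proposition}
\begin{proof}
Fix $x\in U$. We apply Section 2 with $d=n+1$ to the potential
$\Phi=-|y_0|^2\rho(y)$ at the point $(1,x)$. Thus $\zeta=(y_0-1,y-x)$ and
$\eta=(\bar y_0-1,\bar y-\bar x)$. The Taylor series of $r(x,\cdot)$ and
$\hat b_k(x,\cdot)$ involve only $\eta$, and $\Phi|_{\zeta=0}=-\bar y_0r$. By
\eqref{theta},
\[
\Phi-\Phi|_{\zeta=0}=-\bar y_0(y_0\rho-r)=\Theta\cdot\zeta,\qquad
\Theta=-\bar y_0(\rho,\theta_1,\dots,\theta_n).
\]
Hence $D=(\Theta-\Theta|_{\eta=0})\cdot\zeta$. The change of variables
$F(\zeta,\eta)=(\zeta,\Theta-\Theta|_{\eta=0})$ pulls $\zeta\cdot\eta$ back to
$D$, and $\det F'=\det\pa_\eta\Theta=-\bar y_0^n\cJ$. Lemma \ref{parts} ii) gives
\begin{equation}\label{formalCF}
\cI_D(-\bar y_0^n\cJ f)=f(0)\qquad\text{for all }f=f(\zeta).
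\end{equation}

Substitute $t=\bar y_0/\hbar$ and $\sigma=1/y_0$. Then
\[
\nabla_0=\hbar\bigl(\pa_{\eta^0}-\hbar^{-1}\pa_{\eta^0}D\bigr),\qquad
\nabla_j=\pa_{\eta^j}-\hbar^{-1}\pa_{\eta^j}D .
\]
Multiply \eqref{div} on the right by $-\hbar^nf(\zeta)$ and apply $\cI_D$. The
terms with $\nabla_j$ vanish by Lemma \ref{parts} i), and the last term is
$O(\hbar^N)$. The left side gives $f(0)$, by \eqref{formalCF} applied to
$y_0^{-q}f$. Since $N$ is arbitrary,
$\mathsf b=-\sum_k\hbar^k\bar y_0^{\,n-k}\hat b_k(x,\cdot)$ is the reproducing
symbol for $(\Phi,W)$.

Now $W=|\det\tilde g|^\kappa|y_0|^{-2n\kappa}H$. The scalar factor
$|y_0|^{-2n\kappa}$ is a holomorphic change of frame, so it does not affect
$\mathsf a$. At $(1,x)$ we have $\det\tilde g=-J$. Thus \eqref{defa} and
Proposition \ref{graph} give $-b_k=-J^{1-\kappa}a_k^\kappa(\tilde g,H)H^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

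We use the following form of Kohn's theorem on strictly pseudoconvex manifolds;
see \cite{FK}, and \cite{KR} for vector bundles.

\begin{theorem}[Kohn]\label{kohn}
There is a continuous linear operator
$\mathcal P:C^\infty_{0,1}(\overline\Omega,\mathcal E)\to
C^\infty(\overline\Omega,\mathcal E)$ such that
$\dbar\mathcal P\dbar u=\dbar u$ for all
$u\in C^\infty(\overline\Omega,\mathcal E)$.
\end{theorem}

We also need two elementary bounds. Put $\nu=n+|\alpha|$. For
$f\in\mathcal H_\alpha$, the mean value and Cauchy--Schwarz inequalities give
\begin{equation}\label{mean}
|\pa^\bb f(y)|\le C\rho(y)^{-\nu-|\bb|}\|f\|_\alpha,\qquad
\int|f|_h\,Y_{\alpha+q}(\rho)\,dv\le C\|f\|_\alpha\quad(q=0,1,\dots).
\end{equation}
For $\alpha=-1$ one first uses $\|f\|_{L^2(\Omega)}\le C\|f\|_{-1}$. This is the
$L^2$ bound for the Poisson operator of the elliptic operator $\dbar^*\dbar$ on
sections.

Let $U$ be a small coordinate ball centered on $\pa\Omega$. Let $U'\Subset U$ be
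a concentric ball, and let $\chi\in C_c^\infty(U)$ be real and equal to $1$ near
$\overline{U'}$. From now on $r=\hat\rho$ and $\hat b_k$ are actual functions,
with the Hermitian symmetry required in the Introduction. A flat function is a
combination of the $x_i-y_i$ with flat coefficients. So we may choose the
$\theta_i$ so that \eqref{theta} holds exactly.

\begin{lemma}\label{phase}
If $U$ is small and $x,y\in U\cap\overline\Omega$, then
$r(x,y)\notin(-\infty,0)$ and
$|r(x,y)|\ge c\,(\rho(x)+\rho(y)+|x-y|^2)$.
\end{lemma}
\begin{proof}
Put $\xi=x-y$. Taylor's formula and strict pseudoconvexity give
\begin{gather*}
2\operatorname{Re}r=\rho(x)+\rho(y)-\rho_{i\bar j}\xi^i\bar\xi^j+O(|\xi|^3),
\qquad \rho_i\xi^i=r-\rho(y)+O(|\xi|^2),\\
-\rho_{i\bar j}\xi^i\bar\xi^j\ge c|\xi|^2-C|\rho_i\xi^i|^2 .
\end{gather*}
For small $U$ it follows that
$2\operatorname{Re}r+C'|r|^2\ge c'(\rho(x)+\rho(y)+|\xi|^2)$, and also
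$C'|r|\le1$. Both claims follow.
\end{proof}

Thus $\Psi_\beta(r)$ is defined using the principal branch, and its product with
a flat function is smooth up to the boundary.

Call an operator {\it $\mu$-regular} if it maps $\mathcal H_\alpha$ boundedly
into the functions on $U'\cap\Omega$ with bounded derivatives up to order $\mu$.
Call it {\it regular} if this holds for all $\mu$. By \eqref{mean}, a kernel
$\chi(y)s(x,y)Y_{\alpha+q}(\rho(y))$ is $\mu$-regular if the $x$-derivatives of
$s$ up to order $\mu$ are bounded.

We turn amplitudes into kernels by the linear rule
\begin{equation}\label{realize}
\mathcal R(u\,t^m\sigma^q)=u(x,y)\,\Psi_{m+q+\alpha+1}(r)\,Y_{\alpha+q}(\rho(y)),
\qquad u\in\cT .
\end{equation}
For an amplitude $A$ and $x\in U'\cap\Omega$, put
$\mathcal K(A)f(x)=\int\chi(y)\,\mathcal R(A)(x,y)f(y)\,dV(y)$. This operator is
well defined modulo regular operators.

\begin{lemma}\label{exact}
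For every amplitude $A$ and $0\le j\le n$, the operator
$\mathcal K(\nabla_j(\sigma A))$ is regular.
\end{lemma}
\begin{proof}
Let $\sigma A=ut^m\sigma^q$ with $q\ge1$. Put $\gamma=\alpha+q\ge0$ and
$\beta=m+\gamma+1$. We have $Y_\gamma'=Y_{\gamma-1}$ and
$sY_{\gamma-1}=\gamma Y_\gamma$. Modulo polynomials, we also have
$\Psi_\beta'=-\Psi_{\beta+1}$ and $s\Psi_\beta=(\beta-1)\Psi_{\beta-1}$.
Polynomials in $r$ give regular kernels, so we ignore them. Then
\begin{align*}
\mathcal R(\nabla_0(\sigma A))
&=u\bigl(m\Psi_{\beta-1}Y_\gamma+\rho\Psi_{\beta-1}Y_{\gamma-1}
-r\Psi_\beta Y_\gamma\bigr)\\
&=(m+\gamma-\beta+1)\,u\Psi_{\beta-1}Y_\gamma=0,
\end{align*}
and for $j\ge1$
\[
\mathcal R(\nabla_j(\sigma A))
=u_{\bar j}\Psi_\beta Y_\gamma+u\rho_{\bar j}\Psi_\beta Y_{\gamma-1}
-ur_{\bar j}\Psi_{\beta+1}Y_\gamma
=\frac\pa{\pa\bar y_j}\bigl(u\Psi_\beta Y_\gamma\bigr).
\]
Since $f$ is holomorphic, integration by parts leaves the kernel
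$-\chi_{\bar j}u\Psi_\beta Y_\gamma$. It is regular because $d\chi$ vanishes near
$\overline{U'}$.

It remains to justify the integration by parts. For $\alpha=-1$, we may assume by
density that $f$ is smooth on $\overline\Omega$. For $\alpha>-1$, integrate over
$\{\rho>\varepsilon\}$. For fixed $x$ the boundary term is
$O(\varepsilon^{\alpha+1}\int_{\rho=\varepsilon}|f|)$. This tends to zero along a
sequence, because $\int|f|\rho^\alpha dv<\infty$.
\end{proof}

\begin{lemma}\label{CF}
If $\gamma=\alpha+q>\nu+1$, then
$\mathcal K(t^n\sigma^q\cJ)-\pi^n\mathrm{Id}$ is regular.
\end{lemma}
\begin{proof}
This is a local form of the Berndtsson--Andersson formula \cite{BA}, which we
derive as in \cite{And}. Fix $x\in U'\cap\Omega$ and work with forms in $y$. Let
$\iota$ be contraction with $2\pi i\sum(y_j-x_j)\pa/\pa y_j$, and let
$\mathsf d=\iota-\dbar$. This is an antiderivation with $\mathsf d^2=0$. Put
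$\mathsf s=(2\pi i)^{-1}\pa\log|y-x|^2$ and
$\mathsf B=\sum_{k=1}^n\mathsf s\wedge(\dbar\mathsf s)^{k-1}$. The
Bochner--Martinelli formula says that $\mathsf d\mathsf B=1-[x]$ as currents.
Let $w=\sum_kw_{k,k}$ be a compactly supported $C^1$ form with $\mathsf dw=0$.
Integrating the top degree part of $\mathsf d(\mathsf B\wedge w)$ gives
\begin{equation}\label{weight}
w_{0,0}(x)=\int w_{n,n}.
\end{equation}

On $U\cap\Omega$ let $\vartheta=-(2\pi i\rho)^{-1}\sum\theta_jdy_j$. Then
$1+\mathsf d\vartheta=r/\rho-\dbar\vartheta$, and the form
\[
w'=(1+\mathsf d\vartheta)^{-\gamma-1}
=\sum_{k=0}^n\binom{\gamma+k}k\Bigl(\frac\rho r\Bigr)^{\gamma+1+k}
(\dbar\vartheta)^k
\]
is $\mathsf d$-closed. Since $\dbar\rho\wedge\dbar\rho=0$, the form
$\rho^{k+1}(\dbar\vartheta)^k$ is smooth up to the boundary. So $w'$ is
$\rho^\gamma$ times a form smooth up to the boundary. By \eqref{mean}, $w'f$
extended by zero is $C^1$. Also
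\[
(\dbar\vartheta)^n=\frac{n!}{\pi^n}
\det\bigl(-(\theta_i/\rho)_{\bar j}\bigr)dV
=\frac{n!}{\pi^n}\,\rho^{-n-1}\cJ\,dV ,
\]
so $w'_{n,n}=\pi^{-n}\cJ\,\Psi_{n+\gamma+1}(r)Y_\gamma(\rho)\,dV$.

The form $\chi-\dbar\chi\wedge\mathsf B$ is smooth and $\mathsf d$-closed. Apply
\eqref{weight} to $w=(\chi-\dbar\chi\wedge\mathsf B)\wedge w'f$, for which
$w_{0,0}(x)=f(x)$. The term with $\chi$ is
$\pi^{-n}\mathcal K(t^n\sigma^q\cJ)f(x)$. The term with $\dbar\chi$ has kernel
$\rho(y)^\gamma$ times a smooth function of $(x,y)$, so it is regular.
\end{proof}

Let $K^N$ be the sum of the terms with $k<N$ on the right of \eqref{exp}.

\begin{proposition}\label{approx}
If $N\ge\mu+n+\alpha+3$, the following operator is $\mu$-regular:
\[
f\longmapsto f(x)-\int\chi(y)K^N(x,y)W(y)f(y)\,Y_\alpha(\rho(y))\,dV(y).
\]
\end{proposition}
\begin{proof}
Choose $q$ as in Lemma \ref{CF} and apply $\pi^{-n}\mathcal K$ to \eqref{div}.
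The first sum gives the integral in the statement, by Proposition
\ref{identify}. By Lemmas \ref{exact} and \ref{CF}, it remains to treat
$t^{n-N}\sigma R$. A term $ut^{n-N}\sigma^{q'}$, $q'\ge1$, gives a constant
multiple of the kernel
\[
u\,\Psi_{n-N+q'+\alpha+1}(r)\,\rho(y)^{q'-1}\cdot Y_{\alpha+1}(\rho(y)).
\]
We have $\rho(y)\le C|r|$. So the $x$-derivatives of order at most $\mu$ of the
factor before $Y_{\alpha+1}$ are
$O(1+|r|^{N-n-\alpha-2-\mu}|\log|r||)$, which is bounded.
\end{proof}

In the rest of this section $\pa_x^\ba$ and $\pa_y^\bb$ denote real derivatives.

\begin{lemma}\label{interp}
Let $x_0,y_0\in\pa\Omega$. Suppose that $F$ is smooth for $x,y\in\Omega$ near
$x_0,y_0$, and that
\[
|\pa_x^\ba\pa_y^\bb F|\le
C\min\bigl(\rho(x)^{-\nu-|\ba|},\,\rho(y)^{-\nu-|\bb|}\bigr)
\qquad\text{for }|\ba|,|\bb|\le\mu .
\]
If $\mu\ge2\mu'+\nu+1$, then the derivatives with $|\ba|,|\bb|\le\mu'$ are
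bounded near $(x_0,y_0)$.
\end{lemma}
\begin{proof}
Choose an integer $l$ with $\nu+\mu'<l\le\mu-\mu'$. Let $e$ be a constant inward
vector at $x_0$, so that $\rho(x+se)\ge cs$ for $0\le s\le s_0$. Taylor's formula
gives, for any function $u$,
\[
u(x)=\sum_{i<l}\frac{(-s_0)^i}{i!}\,\pa_e^iu(x+s_0e)
+\frac{(-1)^l}{(l-1)!}\int_0^{s_0}s^{l-1}\pa_e^lu(x+se)\,ds .
\]
Apply this to $\pa_x^\ba\pa_y^\bb F$ in both variables, and bound the minimum by
the geometric mean. Every resulting term is bounded, because
$s^{l-1-(\nu+\mu'+l)/2}$ is integrable at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\mu$, and take $N$ as in Proposition \ref{approx}. For
$x\in U'\cap\Omega$ put $k_x(y)=\chi(y)K^N(x,y)^*$. Its columns are smooth
sections over $\overline\Omega$. The functions $\pa_yr$ and $\pa_y\hat b_k$ are
flat, and $d\chi=0$ near $\overline{U'}$. Hence $\dbar k_x(y)$ is smooth in
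$(x,y)$ up to the boundary. By Theorem \ref{kohn}, so is
$e_x=\mathcal P\dbar k_x$, and $k_x-e_x$ is holomorphic. So the columns of
\[
R_x=K_\alpha(\cdot,x)-k_x+e_x
\]
lie in $\mathcal H_\alpha$, and they depend smoothly on $x\in U'\cap\Omega$.

The pairing of $f\in\mathcal H_\alpha$ with $K_\alpha(\cdot,x)-k_x$ is the
operator of Proposition \ref{approx}. The pairing with $e_x$ is regular.
Therefore $\|\pa_x^\ba R_x\|_\alpha\le C$ for $|\ba|\le\mu$. By \eqref{mean}, the
function $F(x,y)=K_\alpha(x,y)-\chi(y)K^N(x,y)=(R_x(y)-e_x(y))^*$ satisfies
\begin{equation}\label{onesided}
|\pa_x^\ba\pa_y^\bb F|\le C_\bb\,\rho(y)^{-\nu-|\bb|}
\qquad(x\in U'\cap\Omega,\ y\in\Omega,\ |\ba|\le\mu).
\end{equation}

For $x,y\in U'\cap\Omega$ we have $F(y,x)=F(x,y)^*$. So \eqref{onesided} also
holds there with $x$ and $y$ exchanged, and Lemma \ref{interp} applies. Since
$\mu$ is arbitrary, this proves ii) and iii).

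Away from the diagonal, $\chi K^N$ is smooth up to the boundary, so
\eqref{onesided} holds there for $K_\alpha$ itself. This proves i) at pairs in
which one point is interior. At a pair of distinct boundary points, use the
estimate in a chart around each point, the symmetry of $K_\alpha$, and Lemma
\ref{interp}.
\end{proof}

\section{The Bergman kernel of vector bundles}

\begin{proof}[Proof of Theorem \ref{bundle}]
Let $\Omega$ be the unit disc bundle in $X=L^*$, which has dimension $n+1$, and
pull $\mathcal E$ back to $X$. Write points off the zero section as
$e^{-w}e_L^*(z)$, where $e_L$ is a local frame of $L$. Near $\pa\Omega$ take
\[
\rho=w+\bar w-\phi(z),\qquad dv=\det g\,dV(z)\,dV(w).
\]
Both are independent of the coordinates and of $e_L$. Here $J=\det g$, so
\eqref{W} holds with $\kappa=1$ and with $H$ the metric of $\mathcal E$.

We claim that $a_k^1(\tilde g,H)=a_k^1(g,H)$. Given a point $z=0$ of $M$, choose
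$e_L$ so that $\phi(0)=0$ and $d\phi(0)=0$. In the ambient coordinates
$(z_0,w',z)$ with $w'=z_0w$, the potential is
\[
-(\bar z_0w'+z_0\bar w')+|z_0|^2\phi(z).
\]
At $z_0=1$, $z=0$, the inverse metric is block diagonal. One block is $g^{-1}$.
The other pairs $z_0$ only with $\bar w'$, and $w'$ only with $\bar z_0$. At the
vertices of a semistable graph, every derivative involving $w'$ or $\bar w'$
vanishes. So only the indices $1,\dots,n$ contribute, and
$G(\tilde g,H)=G(g,H)$. The claim follows from Proposition \ref{graph}. In
particular $b_k=a_k^1(g,H)H^{-1}$ does not depend on $w$.

The space $\mathcal H_{-1}$ is the orthogonal sum, over $m\ge0$, of the spaces of
sections $s(z)e^{-mw}$ with $s\in H^0(M,\mathcal E\otimes L^m)$. Such a section
has squared norm $\pi^{n+1}\|s\|^2$. Hence, if $x$ lies over $z$ and
$\rho(x)=\varepsilon$,
\[
K_{-1}(e^{i\tau}x,x)=\pi^{-n-1}\sum_{m\ge0}e^{-m(\varepsilon-i\tau)}B_m(z)H^{-1}.
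\]
We may take $\hat\rho(e^{i\tau}x,x)=\varepsilon-i\tau$ and
$\hat b_k(e^{i\tau}x,x)=b_k(z)$ for small $\tau$. Let $\varepsilon\to0$ and use
Theorem \ref{main}. As a distribution in $\tau$, the left side is smooth away
from $\tau=0$. Near $\tau=0$ it has the expansion
$\pi^{-n-1}\sum_kb_k\Psi_{n+1-k}(0-i\tau)$.

Modulo smooth functions,
$\Psi_\beta(0-i\tau)=\int_1^\infty e^{is\tau}s^{\beta-1}ds$. After a cutoff near
$\tau=0$, its $m$th Fourier coefficient is therefore
$m^{\beta-1}+O(m^{-\infty})$. A $C^\mu$ remainder contributes $O(m^{-\mu})$.
Thus $B_m\sim\sum_ka_k^1(g,H)m^{n-k}$, and \eqref{z01} finishes the proof.
\end{proof}

We use the conventions of \cite{Xu1}. Thus
$R_{i\bar jk\bar l}=-\Phi_{i\bar jk\bar l}$ in normal coordinates,
$R_{i\bar j}=-\pa_i\pa_{\bar j}\log|\det g|$ and
$\Delta=g^{i\bar j}\pa_i\pa_{\bar j}$. We write $S$ for the scalar curvature.

\begin{example}
Take normal coordinates and a normal frame with $g=I$ and $H=I$ at the point. The
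curvature of $\mathcal E$ is $F_{i\bar j}=-H_{i\bar j}$; put
$\Lambda F=F_{i\bar i}$. The two stable graphs of weight $1$ give
$a_1=\frac12S+\Lambda F$.

Five stable graphs of weight $2$ have marked vertices. The $2$-cycle through
$v_1$ and $v_2$ is not admissible. The $2$-cycle through $v_1$ and an ordinary
vertex with one loop has $\det(A-I)=0$. The other three contribute
\[
-\tfrac12H_{i\bar ij\bar j}+H_{i\bar i}H_{j\bar j}
+\tfrac12\Phi_{i\bar ij\bar j}H_{k\bar k}.
\]
We have $\Delta\Lambda F=-H_{i\bar ij\bar j}+(\Lambda F)^2
+F_{i\bar j}F_{j\bar i}+R_{i\bar j}F_{j\bar i}$. So the contribution equals
\[
\tfrac12\bigl(\Delta\Lambda F+(\Lambda F)^2+S\Lambda F
-F_{i\bar j}F_{j\bar i}-R_{i\bar j}F_{j\bar i}\bigr),
\]
in agreement with \cite[\S4]{Xu1}.
\end{example}

\section{Computations of Fefferman's invariants}

In this section $\Omega\subset\C^n$, and all curvatures are those of
$\tilde g$.

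\begin{proof}[Proof of Corollary \ref{cor}]
Part i) is Theorem \ref{main} on the diagonal, with $\alpha=\kappa=0$ and $H=1$.

For ii), extend $J$ from a neighborhood of $\pa\Omega$ to a positive smooth
function, and let $K'$ be the Bergman kernel for the measure $J\,dV$. Theorem
\ref{main} with $\kappa=1$ and $H=1$ gives
\[
\pi^nK'(x,x)=\sum_{k=0}^n(n-k)!\,a_k^1\,\rho^{k-n-1}+O(|\log\rho|).
\]
The two reproducing properties give
\[
K_0(x,x)-K'(x,x)=\int_\Omega K_0(x,y)\,(J(y)-1)\,K'(y,x)\,dV(y).
\]
By Theorem \ref{main} and Lemma \ref{phase}, the integrand is $O(|r|^{-n-1})$
for $y$ near $x$, and it is bounded elsewhere. Use $\rho(y)$ and
$\operatorname{Im}r$ as two of the real coordinates, and let
$y'\in\mathbb R^{2n-2}$ be the others, centered at $x$. Then
$|r|\ge c(\rho(x)+\rho(y)+|\operatorname{Im}r|+|y'|^2)$, so the integral is
$O(|\log\rho(x)|)$. Since $\varphi$ is smooth, ii) follows.
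\end{proof}

The next proposition eliminates $J$ from the formula for $\psi$. Together with
Corollary \ref{cor}, it gives an explicit form of the expansion in Weyl
invariants whose existence was proved in \cite{BEG,Hir1}. It holds for every
Fefferman defining function.

\begin{proposition}\label{J}
Suppose $J=1+O(\rho^{n+1})$, and put $\lambda_m=m(n-m)$. Then
\[
\log J\sim-\sum_{l>n}c_l\,(-\rho)^l\,\Delta^{l-1}S,\qquad
c_l=\sum_{m=n+1}^l\ \prod_{\substack{0\le i\le l\\ i\ne m}}
\frac1{\lambda_m-\lambda_i}.
\]
\end{proposition}
\begin{proof}
Let $\Phi=-|z_0|^2\rho$. Since $z_0\pa_0\Phi=\Phi$, the $(1,0)$-gradient of
$\Phi$ is $z_0\pa_0$. Its squared length is $\Phi$, and $\Delta\Phi=n+1$. Say
that $u$ has degree $s$ if it is $|z_0|^{2s}$ times a function of $z$. Then
$\Delta u$ has degree $s-1$, and
\begin{equation}\label{sl2}
\Delta(\Phi^mu)=m(m+n+2s)\Phi^{m-1}u+\Phi^m\Delta u .
\end{equation}
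For $s=-m$ this reads $(\Phi\Delta-\lambda_m)(\Phi^mu)=\Phi^{m+1}\Delta u$. So on
functions of degree $0$, the operator $\Phi\Delta-\lambda_m$ maps $O(\rho^m)$ to
$O(\rho^{m+1})$, and
$\Phi^l\Delta^l=\prod_{0\le i<l}(\Phi\Delta-\lambda_i)$.

The $\lambda_m$ with $m>n$ are distinct and negative, while $\lambda_i\ge0$ for
$0\le i\le n$. The $c_l$ are the Newton divided differences of
$1/\prod_{i=0}^n(\lambda-\lambda_i)$ at the nodes
$\lambda_{n+1},\dots,\lambda_l$. Hence the polynomial
$1-\sum_{l=n+1}^Nc_l\prod_{0\le i<l}(\lambda-\lambda_i)$ is divisible by
$\prod_{m=n+1}^N(\lambda-\lambda_m)$. Substitute $\lambda=\Phi\Delta$ and apply
the resulting operator to $\log J=O(\rho^{n+1})$. We get
\[
\log J=\sum_{l=n+1}^Nc_l\,\Phi^l\Delta^l\log J+O(\rho^{N+1}).
\]
Finally, $\Delta\log J=-S$.
\end{proof}

\begin{example}
For the unit ball with $\rho=1-|z|^2$, the ambient metric is flat and $J=1$. Only
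the empty graph contributes, and \eqref{exp} is the exact kernel
$\pi^{-n}\Gamma(n+1+\alpha)(1-x\cdot\bar y)^{-n-1-\alpha}$.

For a general domain and any defining function, the one unmarked stable graph of
weight $1$ and the four of weight $2$ give
\[
a_1^0=-\tfrac12S,\qquad
a_2^0=-\tfrac16\Delta S+\tfrac1{24}|R|^2-\tfrac16|Ric|^2+\tfrac18S^2 .
\]
Here we used the identity for the vertex with three loops from
\cite[\S6]{Xu1}. Squared norms denote contractions with $\tilde g$.
\end{example}

\begin{example}
Let $\rho$ be a Fefferman defining function and let $n\ge3$. Then
$Ric=O(\rho^{n-1})$ and $\nabla Ric=O(\rho^{n-2})$. By \eqref{sl2},
$\Delta^jS=O(\rho^{n-j})$ for $j\le n$. Insert the values of $a_1^1,a_2^1,a_3^1$
from \cite[\S6 and Appendix A]{Xu1} into Corollary \ref{cor} ii). All terms
containing the Ricci or scalar curvature are $O(\rho^{n+1})$, and we obtain
\begin{align*}
\varphi=n!&+\frac{(n-2)!}{24}|R|^2\rho^2
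+\frac{(n-3)!}{24}\Bigl(R_{i\bar jk\bar l;m}R_{j\bar il\bar k;\bar m}\\
&-2R_{i\bar jk\bar l}R_{j\bar im\bar p}R_{l\bar kp\bar m}
+R_{i\bar jk\bar l}R_{j\bar ml\bar p}R_{m\bar ip\bar k}\Bigr)\rho^3+O(\rho^4).
\end{align*}
The term in $\rho^2$ is the known one \cite{Gra,HKN1}.
\end{example}

\begin{example}
Let $J=1+\mathcal O\rho^{n+1}$. By Corollary \ref{cor}, $\psi=-a^0_{n+1}$ on
$\pa\Omega$. The only graph that is linear in the curvature is the vertex with
$n+2$ loops. Its coefficient is $1/(n+2)!$, and its value is $-\Delta^nS$ plus
nonlinear terms. By \eqref{sl2}, $\Delta^nS=-((n+1)!)^2\mathcal O$ on
$\pa\Omega$. Hence
\[
\psi|_{\pa\Omega}=-\frac{(n+1)!}{n+2}\,\mathcal O
+\text{terms at least quadratic in the ambient curvature},
\]
and all the remaining terms are given by \eqref{z01} and \eqref{ak}. For $n=2$,
the constant $-3/2$ agrees with Graham's result \cite{Gra}, which reads
$\psi/2=-3\eta_1$ on $\pa\Omega$ with $\eta_1=\mathcal O/4$.
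\end{example}

\begin{thebibliography}{99}
\bibitem{And} M. Andersson, {\it Integral representation with weights I}, Math.
Ann. {\bf 326} (2003), 1--18.
\bibitem{BEG} T. Bailey, M. Eastwood and C. R. Graham, {\it Invariant theory for
conformal and CR geometry}, Ann. of Math. {\bf 139} (1994), 491--552.
\bibitem{BBS} R. Berman, B. Berndtsson and J. Sj\"ostrand, {\it A direct approach
to Bergman kernel asymptotics for positive line bundles}, Ark. Mat. {\bf 46}
(2008), 197--217.
\bibitem{BA} B. Berndtsson and M. Andersson, {\it Henkin--Ramirez formulas with
weight factors}, Ann. Inst. Fourier {\bf 32} (1982), 91--110.
\bibitem{Bou} L. Boutet de Monvel, {\it Compl\'ement sur le noyau de Bergman},
S\'em. EDP, \'Ecole Polytechnique, 1985--86.
\bibitem{BS} L. Boutet de Monvel and J. Sj\"ostrand, {\it Sur la singularit\'e
des noyaux de Bergman et de Szeg\H o}, Ast\'erisque {\bf 34--35} (1976),
123--164.
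\bibitem{Cat} D. Catlin, {\it The Bergman kernel and a theorem of Tian}, Analysis
and geometry in several complex variables, Birkh\"auser, 1999, 1--23.
\bibitem{EXX1} P. Ebenfelt, M. Xiao and Hang Xu, {\it Bergman kernels over
polarized K\"ahler manifolds, Bergman logarithmic flatness, and a question of
Lu--Tian}, arXiv:2510.22169.
\bibitem{EXX2} P. Ebenfelt, M. Xiao and Hang Xu, {\it Szeg\H o kernels and
logarithmic flatness of K\"ahler metrics}, arXiv:2611.27099.
\bibitem{Eng1} M. Engli\v s, {\it The asymptotics of a Laplace integral on a
K\"ahler manifold}, J. Reine Angew. Math. {\bf 528} (2000), 1--39.
\bibitem{Eng2} M. Engli\v s, {\it Toeplitz operators and weighted Bergman
kernels}, J. Funct. Anal. {\bf 255} (2008), 1419--1457.
\bibitem{EX} M. Engli\v s and Hao Xu, {\it Forelli--Rudin construction and
asymptotic expansion of Szeg\"o kernel on Reinhardt domains}, Osaka J. Math.
{\bf 52} (2015), 905--927.
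\bibitem{Fef1} C. Fefferman, {\it The Bergman kernel and biholomorphic mappings
of pseudoconvex domains}, Invent. Math. {\bf 26} (1974), 1--65.
\bibitem{Fef2} C. Fefferman, {\it Monge--Amp\`ere equations, the Bergman kernel,
and geometry of pseudoconvex domains}, Ann. of Math. {\bf 103} (1976), 395--416.
\bibitem{Fef3} C. Fefferman, {\it Parabolic invariant theory in complex
analysis}, Adv. Math. {\bf 31} (1979), 131--262.
\bibitem{FK} G. Folland and J. J. Kohn, {\it The Neumann problem for the
Cauchy--Riemann complex}, Ann. of Math. Studies 75, Princeton, 1972.
\bibitem{Gam} N. Gammelgaard, {\it A universal formula for deformation
quantization on K\"ahler manifolds}, Adv. Math. {\bf 259} (2014).
\bibitem{Gra} C. R. Graham, {\it Scalar boundary invariants and the Bergman
kernel}, Lecture Notes in Math. 1276, Springer, 1987, 108--135.
\bibitem{Hir1} K. Hirachi, {\it Construction of boundary invariants and the
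logarithmic singularity of the Bergman kernel}, Ann. of Math. {\bf 151} (2000),
151--191.
\bibitem{Hir2} K. Hirachi, {\it A link between the asymptotic expansions of the
Bergman kernel and the Szeg\"o kernel}, Adv. Stud. Pure Math. {\bf 42} (2004),
115--121.
\bibitem{HKN1} K. Hirachi, G. Komatsu and N. Nakazawa, {\it Two methods of
determining local invariants in the Szeg\"o kernel}, Lecture Notes in Pure and
Appl. Math. 143, Dekker, 1993, 77--96.
\bibitem{HKN2} K. Hirachi, G. Komatsu and N. Nakazawa, {\it CR invariants of
weight five in the Bergman kernel}, Adv. Math. {\bf 143} (1999), 185--250.
\bibitem{Kar1} A. Karabegov, {\it On Gammelgaard's formula for a star product
with separation of variables}, arXiv:1205.5236.
\bibitem{Kar2} A. Karabegov, {\it Deformation quantization with separation of
variables of an endomorphism bundle}, arXiv:1307.7204.
\bibitem{Kas} M. Kashiwara, {\it Analyse micro-locale du noyau de Bergman},
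S\'em. Goulaouic--Schwartz, 1976--77.
\bibitem{KS} N. Kerzman and E. M. Stein, {\it The Szeg\"o kernel in terms of
Cauchy--Fantappi\`e kernels}, Duke Math. J. {\bf 45} (1978), 197--224.
\bibitem{KR} J. J. Kohn and H. Rossi, {\it On the extension of holomorphic
functions from the boundary of a complex manifold}, Ann. of Math. {\bf 81}
(1965), 451--472.
\bibitem{Lu} Z. Lu, {\it On the lower order terms of the asymptotic expansion of
Tian--Yau--Zelditch}, Amer. J. Math. {\bf 122} (2000), 235--273.
\bibitem{LT} Z. Lu and G. Tian, {\it The log term of the Szeg\H o kernel}, Duke
Math. J. {\bf 125} (2004), 351--387.
\bibitem{MM} X. Ma and G. Marinescu, {\it Berezin--Toeplitz quantization on
K\"ahler manifolds}, J. Reine Angew. Math. {\bf 662} (2012), 1--56.
\bibitem{PS} M. Palmieri and W.-C. Shen, {\it Toeplitz coefficients and the
Lu--Tian correspondence on Sasakian manifolds}, arXiv:2611.21343.
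\bibitem{Sta} R. Stanley, {\it Enumerative combinatorics}, Vol. 1, Cambridge
Univ. Press.
\bibitem{Xu1} Hao Xu, {\it A closed formula for the asymptotic expansion of the
Bergman kernel}, Comm. Math. Phys. {\bf 314} (2012), 555--585; arXiv:1103.3060.
\bibitem{Xu2} Hao Xu, {\it Bergman kernel and K\"ahler tensor calculus}, Pure
Appl. Math. Q. {\bf 9} (2013).
\bibitem{XY} Hao Xu and S.-T. Yau, {\it Trees and tensors on K\"ahler manifolds},
Ann. Global Anal. Geom. {\bf 44} (2013), 151--168.
\bibitem{Zel} S. Zelditch, {\it Szeg\H o kernels and a theorem of Tian}, Int.
Math. Res. Not. 1998, no. 6, 317--331.
\end{thebibliography}

\end{document}
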